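\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The Wehrl entropy bound in rank two]{The Wehrl entropy bound\\ on symmetric domains of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that coherent states are the only minimizers of the Wehrl entropy in every scalar holomorphic discrete series representation of a simple Hermitian Lie group of real rank two. This includes the conformal groups $SO(n,2)$ in all dimensions, and the weight may be any real number in the discrete series range. The result follows from a sharp inequality between weighted Bergman norms with arbitrary real exponent, which also holds in part of the analytic continuation of the discrete series. As an application we obtain a sharp logarithmic Sobolev inequality for holomorphic functions.
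\end{abstract}

\maketitle

\section{Introduction and main result}

Let $D\subset\C^n$ be an irreducible bounded symmetric domain of rank two in its standard convex realization. It is determined by two integers $a\geq1$ and $b\geq0$, and the complete list is the following.
\[
\begin{array}{l|c|c}
\text{domain} & \text{group} & (a,b)\\ \hline
\text{Lie ball in } \C^n,\ n\geq3 & SO(n,2) & (n-2,0)\\
2\times m \text{ matrices},\ m\geq 2 & SU(2,m) & (2,m-2)\\
\text{skew-symmetric } 5\times5 \text{ matrices} & SO^*(10) & (4,2)\\
\text{exceptional domain in } \C^{16} & E_{6(-14)} & (6,4)
\end{array}
\]
The dimension is $n=a+2b+2$, and $p:=a+b+2$ is called the genus. Attached to $D$ is a polynomial
\[
h(z,w)=1-\langle z,w\rangle+q(z,w),
\]
where $q$ is homogeneous of degree two both in $z$ and in $\overline w$. For $2\times m$ matrices $h(z,w)=\det(1-zw^*)$, and for the Lie ball $q(z,w)=\frac14(z\cdot z)\overline{(w\cdot w)}$. We abbreviate $h(z):=h(z,z)$. With $dV$ denoting Lebesgue measure, $d\lambda:=h^{-p}\,dV$ is invariant under the automorphisms of $D$.

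For $\alpha\geq a/2$ the function $h(z,w)^{-\alpha}$ is the reproducing kernel of a Hilbert space $\cH_\alpha$ of holomorphic functions on $D$, with norm $\|\cdot\|_\alpha$. The automorphisms act on it by an irreducible projective unitary representation. If $\alpha>p-1$, then $\cH_\alpha$ is a weighted Bergman space, that is, $\|f\|_\alpha^2=\int_D|f|^2\,d\mu_\alpha$ for the probability measure
\begin{equation}\label{eq:mu}
d\mu_\alpha:=c_\alpha h^\alpha\,d\lambda,\qquad
c_\alpha:=\frac{\Gamma(\alpha)\,\Gamma(\alpha-\frac a2)}{\pi^n\,\Gamma(\alpha-\frac n2)\,\Gamma(\alpha-p+1)} .
\end{equation}
The representations with $\alpha>p-1$ form the scalar holomorphic discrete series. For all of this we refer to \cite{FaKo,Az}.

The coherent states in $\cH_\alpha$ are the unit vectors
\[
k_w(z):=h(w)^{\alpha/2}\,h(z,w)^{-\alpha},\qquad w\in D .
\]
Let $\alpha>p-1$ and let $\rho$ be a density matrix on $\cH_\alpha$, so $\rho\geq0$ and $\Tr\rho=1$. Its Husimi function $u_\rho(z):=\langle\rho k_z,k_z\rangle_\alpha$ takes values in $[0,1]$ and has integral one with respect to $c_\alpha\,d\lambda$. The Wehrl entropy of $\rho$ is
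\[
S[\rho]:=-c_\alpha\int_D u_\rho\ln u_\rho\,d\lambda\ \in[0,\infty].
\]

For the Heisenberg group, Wehrl \cite{We} conjectured that the corresponding entropy is smallest for coherent states. Lieb \cite{Li} proved this, and Carlen \cite{Ca} showed that there are no other minimizers. Lieb and Solovej treated $SU(2)$ and the symmetric representations of $SU(N)$ \cite{LiSo1,LiSo2}, and suggested that the same phenomenon occurs for a wide class of Lie groups. Recent progress for compact groups is described in \cite{Re}.

Among noncompact simple groups, the problem has been solved in rank one. For $SU(1,1)$ it was posed in \cite{LiSo3} and solved by Kulikov \cite{Ku}; see also \cite{Fr,KuNiOCTi}. For $SU(n,1)$ it was reduced in \cite{LiSu,Si} to the isoperimetric inequality in complex hyperbolic space, a proof of which was recently given by Kalaj \cite{Ka}. These arguments use the fact that the level sets of a coherent state are geodesic spheres, and this fails in higher rank. Our first theorem solves the problem in rank two.

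\begin{theorem}\label{thm:wehrl}
Let $\alpha>p-1$. Then every density matrix $\rho$ on $\cH_\alpha$ satisfies
\begin{equation}\label{eq:wehrl}
S[\rho]\geq S_\alpha:=\alpha\,\frac{d}{d\alpha}\ln c_\alpha .
\end{equation}
Equality holds if and only if $\rho=|k_w\rangle\langle k_w|$ for some $w\in D$.
\end{theorem}

\begin{remarks}
(a) The weight $\alpha$ need not be an integer and may be arbitrarily close to $p-1$. Thus the theorem covers the entire scalar holomorphic discrete series of the universal covering group.\\
(b) In terms of $\psi=\Gamma'/\Gamma$,
\[
S_\alpha=\alpha\big(\psi(\alpha)+\psi(\alpha-\tfrac a2)-\psi(\alpha-\tfrac n2)-\psi(\alpha-p+1)\big).
\]
As $\alpha\to\infty$ this tends to $n$, the value for the Heisenberg group.
\end{remarks}

As in \cite{Li}, we obtain the entropy bound by differentiating a sharp bound on $\int u_\rho^s\,d\lambda$ at $s=1$. For integer $s$ such bounds were proved by van Haastrecht and Zhang \cite{HaZh}, in arbitrary rank and for vector-valued holomorphic discrete series. Integer exponents give no sharp information on the entropy, however, and we have found no result in the literature for noninteger $s$ on an irreducible domain of higher rank. Our main result is the following.

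\begin{theorem}\label{thm:main}
Let $\alpha\geq a/2$ and $s>1$ be real numbers with $s\alpha>p-1$. If $\alpha<\min\{a,n/2\}$, assume in addition that $s>2$. Then, for all $f\in\cH_\alpha$,
\begin{equation}\label{eq:main}
\int_D|f|^{2s}\,d\mu_{s\alpha}\leq\|f\|_\alpha^{2s}.
\end{equation}
Equality holds if and only if $f$ is a multiple of $k_w$ for some $w\in D$.
\end{theorem}

\begin{remarks}
(a) For $\alpha>p-1$ every $s>1$ is allowed. The theorem then says that the critical embedding of weighted Bergman spaces $A^2_\alpha\subset A^{2s}_{s\alpha}$ is contractive.\\
(b) The condition $s\alpha>p-1$ is necessary for the convergence of $\int_D h^{s\alpha}\,d\lambda$. For $\alpha=a/2$, which for $SO(n,2)$ is the representation on solutions of the wave equation, it already implies $s>2$. So the result is complete in this case too.\\
(c) We make no claim about domains of rank three or more, about vector-valued representations, or about general convex functions in place of $u^s$.
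\end{remarks}

Let us outline the proof. Denote by $C(\alpha,\beta)$ the best constant in \eqref{eq:main}, where $\beta=s\alpha$. We move a maximizer so that its center of mass is at the origin, and we test its second variation with the coordinate functions. This device goes back to Hersch \cite{He} and was used for sharp integral inequalities by Frank and Lieb \cite{FrLi}. On a sphere the argument closes because $|z|^2$ is constant. In our situation a term with the weight $2-|z|^2$ is left over.

The main point is that this term can be controlled by the inequality \eqref{eq:main} for \emph{larger} weights. We show that
\[
C(\alpha,\beta)\leq\max\{C(\alpha,\beta+1),\,C(\alpha+1,\beta+1)\}.
\]
A counterexample would therefore persist as the weights tend to infinity, and it would contradict the theorem of Lieb and Carlen on Fock space. Unit steps in the weight appear, in a different role, in the work \cite{Ba,BaBrHaOCPe} on the disk, and the idea of comparing with a classical limit is central to \cite{LiSo1}. The zeros of $f$ need special care, since $f^s$ is not holomorphic. They are handled by a positivity property of fourth order, Lemma \ref{lem:pos}.

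In Section \ref{sec:lsi} we use Theorem \ref{thm:wehrl} to derive a sharp logarithmic Sobolev inequality.

\section{The maximization problem}

We first record the standard facts that we use; see \cite{FaKo,Az,Lo}. Throughout, $\theta:=a/2$, so that $n/2+\theta=p-1$.

Every $z\in\C^n$ has two singular values $t_1\geq t_2\geq0$, and
\[
|z|^2=t_1^2+t_2^2,\qquad h(z)=(1-t_1^2)(1-t_2^2).
\]
The domain $D$ is the open unit ball of the norm $\|z\|_D:=t_1$, and $h(z,w)\neq0$ on $D\times D$.

With respect to the Fischer norm $\|f\|_F^2=\pi^{-n}\int_{\C^n}|f|^2e^{-|z|^2}dV$, the holomorphic polynomials are the orthogonal sum of spaces $\cP_\m$. These are indexed by pairs of integers $\m=(m_1,m_2)$ with $m_1\geq m_2\geq0$, and $\cP_\m$ consists of homogeneous polynomials of degree $|\m|=m_1+m_2$. We write $f_\m$ for the component of $f$ in $\cP_\m$, and $K_\m$ for the reproducing kernel of $\cP_\m$. The Faraut--Kor\'anyi formula states that, for all real $\nu$,
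\begin{equation}\label{eq:FK}
h(z,w)^{-\nu}=\sum_\m(\nu)_\m K_\m(z,w),\qquad(\nu)_\m:=(\nu)_{m_1}(\nu-\theta)_{m_2},
\end{equation}
where $(x)_k=x(x+1)\cdots(x+k-1)$. Consequently, for $\nu>\theta$ the polynomials are dense in $\cH_\nu$ and
\begin{equation}\label{eq:norm}
\|f\|_\nu^2=\sum_\m\frac{\|f_\m\|_F^2}{(\nu)_\m}.
\end{equation}
Aronszajn's theorem on products of reproducing kernels \cite{Ar} gives
\begin{equation}\label{eq:prod}
\|f^m\|_{m\alpha}\leq\|f\|_\alpha^m\qquad\text{for all }\alpha\geq\theta\text{ and }m=1,2,\ldots
\end{equation}

The identity component $G$ of the automorphism group of $D$ is a simple Lie group with trivial center, and it acts transitively on $D$. For each $g\in G$ there is a zero-free holomorphic function $j_g$ such that
\begin{equation}\label{eq:cocycle}
h(gz,gw)=j_g(z)\,h(z,w)\,\overline{j_g(w)}.
\end{equation}
Hence $U_gf:=j_g^\alpha\,(f\circ g)$ is unitary on $\cH_\alpha$ and maps coherent states to multiples of coherent states. For $f\in\cH_\alpha$ we put $u_f:=|f|^2h^\alpha$. Then $u_f\leq\|f\|_\alpha^2$ and $u_{U_gf}=u_f\circ g$. In particular,
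\[
\int_D|f|^{2s}\,d\mu_{s\alpha}=c_{s\alpha}\int_Du_f^s\,d\lambda
\]
does not change when $f$ is replaced by $U_gf$.

For $\alpha>\theta$ and $\beta>\max\{\alpha,p-1\}$ we set $s:=\beta/\alpha$ and
\[
C(\alpha,\beta):=\sup\Big\{\int_D|f|^{2s}\,d\mu_\beta:\ \|f\|_\alpha=1\Big\}.
\]
Every coherent state gives the value $1$, so $C(\alpha,\beta)\geq1$.

\begin{lemma}\label{lem:exist}
The supremum $C(\alpha,\beta)$ is finite and is attained. Every maximizer $f$ satisfies
\begin{equation}\label{eq:EL}
\int_D|f|^{2s-2}f\,\overline\phi\,d\mu_\beta=C(\alpha,\beta)\,\langle f,\phi\rangle_\alpha\qquad\text{for all }\phi\in\cH_\alpha .
\end{equation}
\end{lemma}

\begin{proof}
If $\alpha>p-1$, finiteness is clear from $u_f\leq1$. In general, let $\kappa(z,w):=|\langle k_z,k_w\rangle_\alpha|$. The kernel $\kappa^s$ is $G$-invariant, and $\kappa^s(\cdot,0)=h^{\beta/2}$ lies in $L^r(d\lambda)$ for some $r\in[1,2)$, because $\beta>p-1$. By the Kunze--Stein phenomenon \cite{Co}, convolution with a function in $L^r(G)$, $1\leq r<2$, is bounded on $L^2(G)$. So $\kappa^s$ is the kernel of a bounded operator on $L^2(d\lambda)$, say of norm $N$.

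Let $t=2s/(2s-1)$ and let $\varphi\in C_c(D)$ with $\int|\varphi|^t\,d\lambda=1$. H\"older's inequality gives
\begin{align*}
\Big\|\int_D\varphi(w)k_w\,d\lambda(w)\Big\|_\alpha^2
&\leq\iint\kappa(z,w)\,|\varphi(z)\varphi(w)|\,d\lambda\,d\lambda\\
&\leq\Big(\iint\kappa(z,w)^s\,|\varphi(z)\varphi(w)|^{t/2}\,d\lambda\,d\lambda\Big)^{1/s}\leq N^{1/s}.
\end{align*}
By duality, $\int u_f^s\,d\lambda\leq N\|f\|_\alpha^{2s}$.

Now let $(f_k)$ be a maximizing sequence, and pick $s'<s$ with $s'\alpha>\max\{\alpha,p-1\}$. The integrals $\int u_{f_k}^{s'}\,d\lambda$ are bounded, so $\sup u_{f_k}$ stays away from zero. After applying suitable operators $U_g$, we may assume that $|f_k(0)|$ stays away from zero. A subsequence then converges weakly, and hence pointwise, to some $f$ with $m:=\|f\|_\alpha^2\in(0,1]$. By the Brezis--Lieb lemma \cite{BrLi},
\[
C(\alpha,\beta)=\int_D|f|^{2s}d\mu_\beta+\lim_{k\to\infty}\int_D|f_k-f|^{2s}d\mu_\beta
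\leq C(\alpha,\beta)\big(m^s+(1-m)^s\big).
\]
Thus $m=1$ and $f$ is a maximizer. Equation \eqref{eq:EL} is the Euler--Lagrange equation.
\end{proof}

\begin{lemma}\label{lem:center}
Let $v\geq0$ be a function on $D$ with $0<\int v\,d\lambda<\infty$. Then there is a $g\in G$ such that $\int_Dz\,v(gz)\,d\lambda(z)=0$.
\end{lemma}

\begin{proof}
For $z,w\in D$ the polynomial $\zeta\mapsto h(\zeta z,w)=h(z,\overline\zeta w)$ has degree at most two, equals $1$ at the origin, and does not vanish when $|\zeta|\,\|w\|_D<1$. Factoring it, we find
\begin{equation}\label{eq:hbound}
4\geq|h(z,w)|\geq(1-\|w\|_D)^2\geq\tfrac14h(w)^2 .
\end{equation}
The same holds with $z$ and $w$ interchanged.

We may assume that $\int v\,d\lambda=1$. Consider the smooth function
\[
\Psi(w):=\int_D\ln\frac{|h(z,w)|^2}{h(w)}\,v(z)\,d\lambda(z).
\]
Choose $r<1$ with $\int_{rD}v\,d\lambda\geq\frac9{10}$. By \eqref{eq:hbound}, the logarithm is at least $-\ln h(w)+4\ln(1-r)$ for $z\in rD$, and at least $3\ln h(w)-\ln16$ for all $z\in D$. Hence $\Psi\geq-\frac35\ln h-\text{const}$, and $\Psi$ attains its minimum at some point $g(0)\in D$.

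By \eqref{eq:cocycle} and the invariance of $\lambda$,
\[
\Psi(gw)-\Psi(g0)=\int_D\ln\frac{|h(z,w)|^2}{h(w)}\,v(gz)\,d\lambda(z).
\]
Differentiating with respect to $\overline w$ at $w=0$ gives the assertion.
\end{proof}

\section{Proof of the main result}

\subsection*{Raising the weight by one}

Let $E:=\sum_jz_j\partial_{z_j}$. Since $i(E-\overline E)$ generates the rotations $z\mapsto e^{it}z$, the operators $E$ and $\overline E$ can be interchanged in integrals with respect to rotation invariant measures.

For $\nu>p-1$ and a function $\Phi$ of class $C^1$ near $\overline D$ we define
\begin{gather*}
A_\nu(\Phi):=\int_D\Phi\,d\mu_{\nu+1},\qquad
B_\nu(\Phi):=\frac1\nu\int_DE\Phi\,d\mu_{\nu+1},\\
Q_\nu(\Phi):=\int_D\Phi\,d\mu_\nu-A_\nu(\Phi)-B_\nu(\Phi).
\end{gather*}
These numbers are real if $\Phi$ is real. We also put
\[
J_\nu:=(\nu-a)B_\nu+(2\nu-a)Q_\nu,\qquad
\omega_\nu:=\frac{\nu-n/2}{\nu-\theta}=1-\frac{b+1}{\nu-\theta}.
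\]
Note that $\omega_\nu$ has a positive derivative with respect to $\nu$ on $(\theta,\infty)$.

For $\Phi=|f|^2$ these quantities make sense for all $\nu>\theta$. Indeed, with $\gamma_\m:=m_2(m_1+\theta)$ we have
\begin{equation}\label{eq:poch}
\frac{(\nu+1)_\m}{(\nu)_\m}=\frac{(\nu+m_1)(\nu-\theta+m_2)}{\nu(\nu-\theta)}
=1+\frac{|\m|}\nu+\frac{\gamma_\m}{\nu(\nu-\theta)} .
\end{equation}
Accordingly, for $\nu>\theta$ and $f\in\cH_\nu$ we define
\begin{gather*}
A_\nu[f]:=\|f\|_{\nu+1}^2,\qquad
B_\nu[f]:=\sum_\m\frac{|\m|}\nu\,\|f_\m\|_{\nu+1}^2,\\
Q_\nu[f]:=\sum_\m\frac{\gamma_\m}{\nu(\nu-\theta)}\,\|f_\m\|_{\nu+1}^2,
\end{gather*}
and $J_\nu[f]:=(\nu-a)B_\nu[f]+(2\nu-a)Q_\nu[f]$. The forms $A_\nu[f]$, $B_\nu[f]$, $Q_\nu[f]$ are nonnegative and, by \eqref{eq:norm} and \eqref{eq:poch}, their sum is $\|f\|_\nu^2$. If $f$ is a polynomial and $\nu>p-1$, they coincide with $A_\nu(|f|^2)$, $B_\nu(|f|^2)$, $Q_\nu(|f|^2)$.

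\begin{lemma}\label{lem:moment}
For $\nu>p-1$ and $\Phi$ as above,
\begin{equation}\label{eq:moment1}
\int_D(\nu|z|^2-n)\,\Phi\,d\mu_\nu=\omega_\nu J_\nu(\Phi).
\end{equation}
For $\nu>\theta$, multiplication by $z_j$ is bounded on $\cH_\nu$ and
\begin{equation}\label{eq:moment2}
\nu\sum_{j=1}^n\|z_jf\|_\nu^2-n\|f\|_\nu^2=\omega_\nu J_\nu[f].
\end{equation}
\end{lemma}

\begin{proof}
From $h=1-|z|^2+q$ and $Eh=-|z|^2+2q$ we get
\[
2-|z|^2=2h-Eh .
\]
This identity is special to rank two. The function $h^{\nu+1-p}$ is absolutely continuous along rays from the origin and vanishes on $\partial D$. We integrate by parts along these rays and use $2(\nu+1-p)+n=2\nu-a$ to obtain
\[
\int_D(2-|z|^2)\,\Phi\,h^{\nu-p}\,dV
=\frac1{\nu+1-p}\int_D\big((2\nu-a)\Phi+E\Phi\big)h^{\nu+1-p}\,dV .
\]
By \eqref{eq:mu} we have $c_\nu/c_{\nu+1}=\omega_\nu(\nu+1-p)/\nu$, and therefore
\[
\nu\int_D(2-|z|^2)\,\Phi\,d\mu_\nu=\omega_\nu\big((2\nu-a)A_\nu(\Phi)+\nu B_\nu(\Phi)\big).
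\]
Subtracting this from $(2\nu-n)\int\Phi\,d\mu_\nu=\omega_\nu(2\nu-a)(A_\nu+B_\nu+Q_\nu)(\Phi)$ gives \eqref{eq:moment1}.

For a fixed polynomial $f$, both sides of \eqref{eq:moment2} are rational functions of $\nu$. They agree for $\nu>p-1$, and hence for $\nu>\theta$. Since $J_\nu[\cdot]$ is a bounded form on $\cH_\nu$, the lemma follows by density.
\end{proof}

\subsection*{A positivity lemma}

If $f^s$ is holomorphic near $\overline D$, then $Q_\nu(|f|^{2s})=Q_\nu[f^s]\geq0$. We now show that this inequality survives when $f$ has zeros.

\begin{lemma}\label{lem:pos}
If $\nu>p-1$, $s>1$ and $f$ is a holomorphic polynomial, then $Q_\nu(|f|^{2s})\geq0$.
\end{lemma}

\begin{proof}
\noindent\textsc{Step I.} With $\one=(1,1)$, we claim that
\begin{equation}\label{eq:capelli}
q\,K_\m=\gamma_{\m+\one}\,K_{\m+\one}\qquad\text{for all }\m .
\end{equation}
This is a form of the classical Cayley--Capelli identity, and we include a short derivation. Let $E$ act on the first variable. Since $h-Eh=1-q$, we have
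\[
(1+\nu^{-1}E)\,h^{-\nu}=(1-q)\,h^{-\nu-1}.
\]
We insert \eqref{eq:FK}, and use \eqref{eq:poch} together with $(\nu)_{\m+\one}=\nu(\nu-\theta)(\nu+1)_\m$. The result is that, for all $\nu>\theta$,
\[
\sum_\m(\nu+1)_\m\,qK_\m=\sum_\m(\nu+1)_\m\,\gamma_{\m+\one}K_{\m+\one}.
\]
Comparing terms of equal degree, it suffices to check that for each $k$ the polynomials $x\mapsto(x)_{k-j}(x-\theta)_j$, $0\leq j\leq k/2$, are linearly independent. This holds because at $x=i-k$, where $0\leq i\leq k/2$, those with $j<i$ vanish and the one with $j=i$ does not.

\medskip
\noindent\textsc{Step II.} By \eqref{eq:capelli} with $\m=0$ we can write $q(z,w)=\sum_i\eta_i(z)\overline{\eta_i(w)}$ with homogeneous quadratic polynomials $\eta_i$. Let $\cD_i$ be the adjoint of multiplication by $\eta_i$ in the Fischer inner product. It is a homogeneous holomorphic differential operator of order two with constant coefficients. In these terms, \eqref{eq:capelli} says that
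\[
\sum_i\|(\cD_i\phi)_\m\|_F^2=\gamma_{\m+\one}\|\phi_{\m+\one}\|_F^2
\]
for every holomorphic polynomial $\phi$. Dividing by $(\nu+2)_\m$ and summing over $\m$, we obtain
\[
\sum_i\|\cD_i\phi\|_{\nu+2}^2=d_\nu\,Q_\nu[\phi],\qquad d_\nu:=\nu(\nu+1)(\nu-\theta)(\nu+1-\theta)>0 .
\]
By polarization,
\begin{equation}\label{eq:Qlocal}
d_\nu\,Q_\nu(\Phi)=\sum_i\int_D\cD_i\overline{\cD_i}\,\Phi\,d\mu_{\nu+2}
\end{equation}
for every polynomial $\Phi$ in $z$ and $\overline z$. By approximation in $C^4(\overline D)$, this holds for every smooth function $\Phi$ on $\C^n$.

\medskip
\noindent\textsc{Step III.} Let $\chi$ be a smooth function on $\C$ and let $\cD=\sum c_{jk}\partial_{z_j}\partial_{z_k}$ be one of the $\cD_i$. The functions $\sigma_1:=\cD f$ and $\sigma_2:=\sum c_{jk}\,\partial_{z_j}f\,\partial_{z_k}f$ are holomorphic, so the chain rule gives
\begin{equation}\label{eq:chain}
\cD\overline\cD\,(\chi\circ f)=\sum_{k,l=1}^2(\partial^k\overline\partial{}^{\,l}\chi)(f)\,\sigma_k\overline{\sigma_l}.
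\end{equation}

Now consider $\chi_0(\zeta):=|\zeta|^{2s}$. Away from the origin, $\partial^k\overline\partial{}^{\,l}\chi_0=\partial^k\zeta^s\,\overline{\partial^l\zeta^s}$ for any local branch of $\zeta^s$. So the matrix $(\partial^k\overline\partial{}^{\,l}\chi_0)_{k,l=1,2}$ is positive semidefinite there. Since $\chi_0$ is homogeneous of degree $2s>2$, its derivatives of order at most four are locally integrable on $\C$ and agree with its distributional derivatives.

Hence the matrix is everywhere positive semidefinite for the convolution $\chi_\eps$ of $\chi_0$ with a nonnegative mollifier. By \eqref{eq:Qlocal} and \eqref{eq:chain}, $Q_\nu(\chi_\eps\circ f)\geq0$. As $\eps\to0$, the functions $\chi_\eps\circ f$ converge to $|f|^{2s}$ in $C^1(\overline D)$, and the lemma follows.
\end{proof}

\subsection*{A lower bound on the second moment}

We abbreviate
\[
C_+(\alpha,\beta):=\max\{C(\alpha,\beta+1),\,C(\alpha+1,\beta+1)\}.
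\]

\begin{proposition}\label{prop:key}
Let $\alpha>\theta$, $\beta=s\alpha>\max\{\alpha,p-1\}$ and $M\geq C_+(\alpha,\beta)$. For $f\in\cH_\alpha$ with $\|f\|_\alpha=1$ put
\[
L:=\int_D|f|^{2s}\,d\mu_\beta,\qquad
I:=\frac1{\omega_\beta}\int_D(\beta|z|^2-n)\,|f|^{2s}\,d\mu_\beta .
\]
Then
\begin{align}
I&\geq(\beta-a)\big(L-M\|f\|_{\alpha+1}^2\big),\label{eq:key1}\\
I&\geq M\,J_\alpha[f]+(\alpha+\beta-a)(L-M).\label{eq:key2}
\end{align}
\end{proposition}

\begin{proof}
Note that $\beta>a$ and $\omega_\beta>0$. By Lemma \ref{lem:exist} all terms are continuous in $f\in\cH_\alpha$, so we may assume that $f$ is a polynomial. We write $A,B,Q$ for $A_\alpha[f],B_\alpha[f],Q_\alpha[f]$, and $A',B',Q'$ for the values of $A_\beta,B_\beta,Q_\beta$ on the $C^2$ function $|f|^{2s}$. Thus $A+B+Q=1$ and $A'+B'+Q'=L$.

For holomorphic polynomials $\phi_1,\phi_2$, H\"older's inequality gives
\begin{align}
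\int_D|\phi_1|^{2s-2}|\phi_2|^2\,d\mu_{\beta+1}
&\leq\Big(\int_D|\phi_1|^{\frac{2(\beta+1)}\alpha}d\mu_{\beta+1}\Big)^{\frac{\beta-\alpha}{\beta+1}}
\Big(\int_D|\phi_2|^{\frac{2(\beta+1)}{\alpha+1}}d\mu_{\beta+1}\Big)^{\frac{\alpha+1}{\beta+1}}\notag\\
&\leq M\,\|\phi_1\|_\alpha^{2s-2}\,\|\phi_2\|_{\alpha+1}^2 .\label{eq:holder}
\end{align}
The choice $\phi_1=\phi_2=f$ yields
\begin{equation}\label{eq:A}
A'\leq MA .
\end{equation}

To bound $B'$ we use an identity of Hardy--Stein type. Let $f_t(z):=f(e^{-t}z)$. Then
\[
-\frac d{dt}\int_DE|f_t|^{2s}\,d\mu_{\beta+1}
=2\int_DE\overline E\,|f_t|^{2s}\,d\mu_{\beta+1}
=2s^2\int_D|f_t|^{2s-2}|Ef_t|^2\,d\mu_{\beta+1}.
\]
We integrate over $t\in(0,\infty)$ and apply \eqref{eq:holder}. Since $\|f_t\|_\alpha\leq1$, we get
\[
\beta B'\leq2s^2M\int_0^\infty\|Ef_t\|_{\alpha+1}^2\,dt
=s^2M\sum_\m|\m|\,\|f_\m\|_{\alpha+1}^2=s^2M\alpha B .
\]
Equivalently,
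\begin{equation}\label{eq:B}
\alpha B'\leq\beta MB .
\end{equation}

By \eqref{eq:moment1},
\[
I=(\beta-a)(L-A')+\beta Q',
\]
and $Q'\geq0$ by Lemma \ref{lem:pos}. Dropping the last term and using \eqref{eq:A} gives \eqref{eq:key1}. Alternatively, we can use $\beta Q'\geq\alpha Q'=\alpha(L-A'-B')$. Together with \eqref{eq:A} and \eqref{eq:B} this gives
\begin{align*}
I&\geq(\alpha+\beta-a)(L-MA)-\beta MB\\
&=(\alpha+\beta-a)(L-M)+M\big((\alpha-a)B+(\alpha+\beta-a)Q\big).
\end{align*}
Since $\beta>\alpha$ and $Q\geq0$, this implies \eqref{eq:key2}.
\end{proof}

\subsection*{The second variation}

We call a pair $(\alpha,\beta)$ \emph{admissible} if
\[
\alpha\geq\min\{a,n/2\}\qquad\text{and}\qquad\beta>\max\{\alpha,p-1\}.
\]
In this case $\alpha>\theta$, and the pairs $(\alpha,\beta+1)$ and $(\alpha+1,\beta+1)$ are admissible as well.

\begin{proposition}\label{prop:step}
Let $(\alpha,\beta)$ be admissible and assume that $C(\alpha,\beta)\geq C_+(\alpha,\beta)$. Then every maximizer for $C(\alpha,\beta)$ is a multiple of a coherent state. In particular, $C(\alpha,\beta)=1$.
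\end{proposition}

\begin{proof}
Write $C=C(\alpha,\beta)$ and let $f$ be a maximizer. By Lemma \ref{lem:center} with $v=u_f^s$, we may assume that $\int z\,|f|^{2s}\,d\mu_\beta=0$. Then $\langle f,z_jf\rangle_\alpha=0$ by \eqref{eq:EL}. Hence, for $\eps\in\C$,
\[
\int_D|1+\eps z_j|^{2s}|f|^{2s}\,d\mu_\beta\leq C\big(1+|\eps|^2\|z_jf\|_\alpha^2\big)^s .
\]
The average of $|1+\eps z_j|^{2s}$ over the argument of $\eps$ is $1+s^2|\eps z_j|^2+O(|\eps|^4)$, uniformly on $D$. Comparing the terms of order $|\eps|^2$, we find
\[
s\int_D|z_j|^2|f|^{2s}\,d\mu_\beta\leq C\|z_jf\|_\alpha^2 .
\]
We multiply by $\alpha$, sum over $j$ and subtract $nC$. By \eqref{eq:moment2}, and with $I$ as in Proposition \ref{prop:key}, the result is
\begin{equation}\label{eq:SV}
\omega_\beta\,I\leq\omega_\alpha\,C\,J_\alpha[f].
\end{equation}

On the other hand, our assumption allows us to apply Proposition \ref{prop:key} with $M=L=C$. This gives
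\begin{equation}\label{eq:lower}
I\geq C\,J_\alpha[f]\qquad\text{and}\qquad I\geq C(\beta-a)\big(B_\alpha[f]+Q_\alpha[f]\big)\geq0 .
\end{equation}
If $\alpha\geq n/2$, then $0\leq\omega_\alpha<\omega_\beta$. So \eqref{eq:SV} and \eqref{eq:lower} give $\omega_\beta I\leq\omega_\alpha I$, and hence $I=0$. Otherwise $a\leq\alpha<n/2$. Then $\omega_\alpha<0$ and $J_\alpha[f]\geq0$, so again $I=0$. In both cases \eqref{eq:lower} implies $B_\alpha[f]=0$, which means that $f$ is constant.
\end{proof}

\subsection*{The limit of large weights}

For $s\geq1$ let $dm_s:=(s/\pi)^ne^{-s|z|^2}dV$. We shall use the inequality of Lieb and Carlen \cite{Li,Ca}: for every entire function $F$ on $\C^n$,
\begin{equation}\label{eq:fock}
\int_{\C^n}|F|^{2s}\,dm_s\leq\Big(\int_{\C^n}|F|^2\,dm_1\Big)^s .
\end{equation}

\begin{lemma}\label{lem:limit}
If the pairs $(\alpha_k,\beta_k)$ are admissible and $\beta_k\to\infty$, then $C(\alpha_k,\beta_k)\to1$.
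\end{lemma}

\begin{proof}
By \eqref{eq:prod}, $C(\alpha,\beta)\leq C(m\alpha,\beta)$ for every positive integer $m$ with $m\alpha<\beta$. Taking the largest such $m$, we may assume that $s_k:=\beta_k/\alpha_k\in(1,2]$. Then $\alpha_k\to\infty$, and we may assume that $\alpha_k\geq2p$.

Let $f_k$ be a maximizer for $C_k:=C(\alpha_k,\beta_k)$, and let $u_k:=|f_k|^2h^{\alpha_k}\leq1$. Then
\begin{equation}\label{eq:density}
|f_k|^{2s_k-2}\,d\mu_{\beta_k}=\frac{c_{\beta_k}}{c_{\alpha_k}}\,u_k^{s_k-1}\,d\mu_{\alpha_k},
\qquad\text{so}\qquad
C_k\leq\frac{c_{\beta_k}}{c_{\alpha_k}}\,(\sup u_k)^{s_k-1}.
\end{equation}
Since $c_\nu\sim(\nu/\pi)^n$ as $\nu\to\infty$, the sequence $(C_k)$ is bounded.

Suppose that the lemma fails. Then, along a subsequence, $C_k\to C_\infty>1$ and $s_k\to s\in[1,2]$, and thus $c_{\beta_k}/c_{\alpha_k}\to s^n$. It follows from \eqref{eq:density} that $s>1$ and that $\sup u_k$ stays away from zero. Using the action of $G$, we may assume that $|f_k(0)|$ stays away from zero.

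We now dilate $D$ by the factor $\sqrt{\alpha_k}$. The images of $\mu_{\alpha_k}$ and $\mu_{\beta_k}$ have densities that converge locally uniformly to those of $m_1$ and $m_s$. Since $h(z)\leq e^{-|z|^2}$ on $D$, these densities are bounded by a fixed multiple of $e^{-|z|^2/2}$. The functions $F_k(z):=f_k(z/\sqrt{\alpha_k})$ are locally bounded because $u_k\leq1$. So a subsequence converges locally uniformly to an entire function $F$. We have $F(0)\neq0$, $|F|^2\leq e^{|z|^2}$ and, by Fatou's lemma, $\int|F|^2\,dm_1\leq1$.

Fix a holomorphic polynomial $\phi$, apply \eqref{eq:EL} with the test function $\phi(\sqrt{\alpha_k}\,z)$, and rescale. By \eqref{eq:density} and the Cauchy--Schwarz inequality, the contribution of $\{|z|>R\}$ to either side is at most a constant times
\[
\Big(\int_{|z|>R}|\phi|^2e^{-|z|^2/2}\,dV\Big)^{1/2},
\]
uniformly in $k$. We may therefore pass to the limit, and we obtain
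\[
\int_{\C^n}|F|^{2s-2}F\,\overline\phi\,dm_s=C_\infty\int_{\C^n}F\,\overline\phi\,dm_1 .
\]
Since $|F|^{2s-2}\,dm_s\leq s^n\,dm_1$, we can let $\phi$ tend to $F$ in $L^2(m_1)$. Then \eqref{eq:fock} yields $C_\infty\leq(\int|F|^2\,dm_1)^{s-1}\leq1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $C(\alpha,\beta)>1$ for some admissible pair. Then $C(\alpha,\beta)<C_+(\alpha,\beta)$ by Proposition \ref{prop:step}. Iterating this, we find admissible pairs $(\alpha_k,\beta+k)$ with $C(\alpha_k,\beta+k)\geq C(\alpha,\beta)>1$ for all $k$. This contradicts Lemma \ref{lem:limit}.

Hence $C(\alpha,\beta)=1$ for all admissible pairs. In particular, the assumption of Proposition \ref{prop:step} is always satisfied, and that proposition identifies the maximizers. This proves the theorem for $\alpha\geq\min\{a,n/2\}$.

Finally, let $\alpha\geq a/2$, $s>2$ and $s\alpha>p-1$. Then the pair $(2\alpha,s\alpha)$ is admissible, and by \eqref{eq:prod}
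\[
\int_D|f|^{2s}\,d\mu_{s\alpha}\leq\|f^2\|_{2\alpha}^s\leq\|f\|_\alpha^{2s}.
\]
If equality holds, then $f^2$ is a multiple of $h(\cdot,w)^{-2\alpha}$ for some $w\in D$, and so $f$ is a multiple of $k_w$.
\end{proof}

\section{Proof of the entropy bound}

Inequality \eqref{eq:wehrl} follows from Theorem \ref{thm:main} by differentiation. The cases of equality do not, and for them we return to Proposition \ref{prop:key}.

\begin{proof}[Proof of Theorem \ref{thm:wehrl}]
\noindent\textsc{Step I.} Let $\|f\|_\alpha=1$, $u:=u_f$ and $dP:=|f|^2\,d\mu_\alpha$. The entropy of $|f\rangle\langle f|$ is $S[f]=-\int\ln u\,dP$, and we may assume that it is finite. We have
\[
|f|^{2s}\,d\mu_{s\alpha}=\frac{c_{s\alpha}}{c_\alpha}\,u^{s-1}\,dP
\qquad\text{and}\qquad0\leq\frac{1-u^{s-1}}{s-1}\leq-\ln u .
\]
So, by dominated convergence, for every bounded function $\varphi$,
\begin{equation}\label{eq:deriv}
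\frac d{ds}\Big|_{s=1^+}\int_D\varphi\,|f|^{2s}\,d\mu_{s\alpha}=\int_D\varphi\,(S_\alpha+\ln u)\,dP .
\end{equation}
For $\varphi=1$ the right side is $S_\alpha-S[f]$. By Theorem \ref{thm:main} the left side is nonpositive, and it vanishes for coherent states. This proves \eqref{eq:wehrl} for pure states, with equality for coherent states.

\medskip
\noindent\textsc{Step II.} Assume that $S[f]=S_\alpha$. By Lemma \ref{lem:center} we may assume that $\int z\,dP=0$. Then $m:=\|(1+\eps z_j)f\|_\alpha^2=1+|\eps|^2\int|z_j|^2\,dP$. Step I, applied to $m^{-1/2}(1+\eps z_j)f$, gives
\[
\int_D|1+\eps z_j|^2\big(\ln|1+\eps z_j|^2+\ln u+S_\alpha\big)\,dP\leq m\ln m .
\]
For $|\zeta|<1$ the average of $|1+\zeta|^2\ln|1+\zeta|^2$ over the argument of $\zeta$ equals $2|\zeta|^2$. We average over the argument of $\eps$, compare the terms of order $|\eps|^2$ and sum over $j$. This yields
\begin{equation}\label{eq:SVent}
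\int_D|z|^2(1+S_\alpha+\ln u)\,dP\leq0 .
\end{equation}

Next consider
\[
T(s):=\int_D(s\alpha|z|^2-n)\,|f|^{2s}\,d\mu_{s\alpha}.
\]
By \eqref{eq:deriv} and $S[f]=S_\alpha$, the right derivative $T'(1)$ is $\alpha$ times the left side of \eqref{eq:SVent}. For the same reason, $\int|f|^{2s}\,d\mu_{s\alpha}=1+o(s-1)$. Theorem \ref{thm:main} allows us to use \eqref{eq:key2} with $M=1$, and we obtain
\[
T(s)\geq\omega_{s\alpha}J_\alpha[f]+o(s-1).
\]
Since $T(1)=\omega_\alpha J_\alpha[f]$ by \eqref{eq:moment2}, it follows that
\[
0\geq T'(1)\geq\frac{\alpha(b+1)}{(\alpha-\theta)^2}\,J_\alpha[f].
\]
As $\alpha>p-1>a$, this forces $B_\alpha[f]=0$. So $f$ is constant.

\medskip
\noindent\textsc{Step III.} Write a general density matrix as $\rho=\sum_j\rho_j|f_j\rangle\langle f_j|$, with $\rho_j>0$ and orthonormal $f_j$. By the concavity of $-u\ln u$,
\[
S[\rho]\geq\sum_j\rho_jS[f_j]\geq S_\alpha .
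\]
If equality holds, then each $f_j$ is a multiple of a coherent state by Step II. No two coherent states are orthogonal, so the sum consists of a single term.
\end{proof}

\section{A logarithmic Sobolev inequality for holomorphic functions}\label{sec:lsi}

In Fock space, Lieb's entropy bound is equivalent to a logarithmic Sobolev inequality for entire functions, in which the energy is the mean degree. On $D$ the degree is replaced by
\[
\ell_\alpha(\m):=\sum_{i=0}^{m_1-1}\frac\alpha{\alpha+i}+\sum_{i=0}^{m_2-1}\frac\alpha{\alpha-\frac a2+i}.
\]
This quantity grows only logarithmically in $\m$, and it tends to $|\m|$ as $\alpha\to\infty$.

\begin{theorem}\label{thm:lsi}
Let $\alpha>p-1$. Then, for all $f\in\cH_\alpha$ with $\|f\|_\alpha=1$,
\[
\int_D|f|^2\ln|f|^2\,d\mu_\alpha\leq\sum_\m\ell_\alpha(\m)\,\|f_\m\|_\alpha^2 .
\]
If the right side is finite, then equality holds if and only if $f$ is a multiple of a coherent state.
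\end{theorem}

\begin{proof}
By \eqref{eq:mu} and \eqref{eq:norm}, for $t>0$,
\[
\int_D|f|^2\,\frac{1-h^t}t\,d\mu_\alpha
=\sum_\m\frac1t\Big(1-\frac{c_\alpha\,(\alpha)_\m}{c_{\alpha+t}\,(\alpha+t)_\m}\Big)\|f_\m\|_\alpha^2 .
\]
As $t\downarrow0$ the integrand increases. So does each term of the sum, as one sees by applying the identity to $f_\m$. Since $\ell_\alpha(\m)=\alpha\frac d{d\alpha}\ln(\alpha)_\m$, monotone convergence gives
\[
-\alpha\int_D|f|^2\ln h\,d\mu_\alpha=S_\alpha+\sum_\m\ell_\alpha(\m)\|f_\m\|_\alpha^2 .
\]
We may assume that the sum is finite. Inserting $\ln u_f=\ln|f|^2+\alpha\ln h$ into the definition of the entropy, we find
\[
S[f]-S_\alpha=\sum_\m\ell_\alpha(\m)\|f_\m\|_\alpha^2-\int_D|f|^2\ln|f|^2\,d\mu_\alpha .
\]
The assertion now follows from Theorem \ref{thm:wehrl}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Az} J. Arazy, \emph{A survey of invariant Hilbert spaces of analytic functions on bounded symmetric domains}. Contemp. Math. \textbf{185} (1995), 7--65.

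\bibitem{Ar} N. Aronszajn, \emph{Theory of reproducing kernels}. Trans. Amer. Math. Soc. \textbf{68} (1950), 337--404.

\bibitem{Ba} J. Bandyopadhyay, \emph{Optimal concentration for $SU(1,1)$ coherent state transforms and an analogue of the Lieb--Wehrl conjecture for $SU(1,1)$}. Comm. Math. Phys. \textbf{285} (2009), 1065--1086.

\bibitem{BaBrHaOCPe} F. Bayart, O. F. Brevig, A. Haimi, J. Ortega-Cerd\`a, K.-M. Perfekt, \emph{Contractive inequalities for Bergman spaces and multiplicative Hankel forms}. Trans. Amer. Math. Soc. \textbf{371} (2019), 681--707.

\bibitem{BrLi} H. Brezis, E. H. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}. Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

\bibitem{Ca} E. A. Carlen, \emph{Some integral identities and inequalities for entire functions and their application to the coherent state transform}. J. Funct. Anal. \textbf{97} (1991), 231--249.

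\bibitem{Co} M. Cowling, \emph{The Kunze--Stein phenomenon}. Ann. of Math. \textbf{107} (1978), 209--234.

\bibitem{FaKo} J. Faraut, A. Kor\'anyi, \emph{Function spaces and reproducing kernels on bounded symmetric domains}. J. Funct. Anal. \textbf{88} (1990), 64--89.

\bibitem{Fr} R. L. Frank, \emph{Sharp inequalities for coherent states and their optimizers}. Adv. Nonlinear Stud. \textbf{23} (2023), 20220050.

\bibitem{FrLi} R. L. Frank, E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}. Ann. of Math. \textbf{176} (2012), 349--381.

\bibitem{HaZh} R. van Haastrecht, G. Zhang, \emph{Wehrl inequalities for matrix coefficients of holomorphic discrete series}. arXiv:2412.18382.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}. C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{Ka} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}. arXiv:2607.20055.

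\bibitem{Ku} A. Kulikov, \emph{Functionals with extrema at reproducing kernels}. Geom. Funct. Anal. \textbf{32} (2022), 938--949.

\bibitem{KuNiOCTi} A. Kulikov, F. Nicola, J. Ortega-Cerd\`a, P. Tilli, \emph{A monotonicity theorem for subharmonic functions on manifolds}. arXiv:2212.14008.

\bibitem{LiSu} X. Li, G. Su, \emph{Contraction property on complex hyperbolic ball}. arXiv:2411.01911.

\bibitem{Li} E. H. Lieb, \emph{Proof of an entropy conjecture of Wehrl}. Comm. Math. Phys. \textbf{62} (1978), 35--41.

\bibitem{LiSo1} E. H. Lieb, J. P. Solovej, \emph{Proof of an entropy conjecture for Bloch coherent spin states and its generalizations}. Acta Math. \textbf{212} (2014), 379--398.

\bibitem{LiSo2} E. H. Lieb, J. P. Solovej, \emph{Proof of the Wehrl-type entropy conjecture for symmetric $SU(N)$ coherent states}. Comm. Math. Phys. \textbf{348} (2016), 567--578.

\bibitem{LiSo3} E. H. Lieb, J. P. Solovej, \emph{Wehrl-type coherent state entropy inequalities for $SU(1,1)$ and its $AX+B$ subgroup}. In: Partial differential equations, spectral theory, and mathematical physics, EMS Press, 2021. arXiv:1906.00223.

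\bibitem{Lo} O. Loos, \emph{Bounded symmetric domains and Jordan pairs}. Lecture notes, University of California, Irvine, 1977.

\bibitem{Re} R. Reuvers, \emph{Minimal output entropy for the channels that add or remove a box of a Young diagram, and a Pauli principle for every permutation symmetry}. arXiv:2609.33498.

\bibitem{Si} M. Singh, \emph{On the Lieb--Wehrl entropy conjecture for $SU(N,1)$}. arXiv:2501.10061.

\bibitem{We} A. Wehrl, \emph{On the relation between classical and quantum-mechanical entropy}. Rep. Math. Phys. \textbf{16} (1979), 353--358.

\end{thebibliography}

\end{document}
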